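# On Order Ideals of Syzygies of Finite Projective Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an elementary proof of Dutta's theorem on the grade of order ideals of minimal generators of syzygies in mixed characteristic. The proof needs none of his additional hypotheses, and so gives the order ideal conjecture over every local ring of residue characteristic $p>0$. The Cohen–Macaulay modules it requires are constructed from one explicit system of equations in Witt coordinates. Neither perfectoid theory nor any earlier existence theorem for big or almost Cohen–Macaulay modules is used. A short proof of Dutta's embedding theorem is included.

*AMS Subject Classification:* Primary 13D02, 13D22; Secondary 13C14, 13F35.

*Key words and phrases:* Projective dimension, grade, order ideal, syzygy, Witt vector, big Cohen–Macaulay module.

---

This note concerns two theorems of Dutta [D] on finitely generated modules of finite projective dimension. The first, [D, Theorem 1.2], embeds such a module in one whose projective dimension stays finite modulo a regular sequence. We reprove it in Section 1 by a short form of the construction of Auslander and Buchweitz [A-B].

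The second is the main theorem of [D] and is our subject. For an element $\beta$ of an $R$-module $S$, put $\mathcal O_S(\beta)=\{f(\beta)\mid f\in\operatorname{Hom}_R(S,R)\}$.

**Order Ideal Conjecture.** *If $M$ is a finitely generated module of finite projective dimension over a local ring $R$, and $\beta$ is a minimal generator of its $i$-th minimal syzygy $S_i$, where $i>0$, then $\operatorname{grade}\mathcal O_{S_i}(\beta)\ge i$.*

Evans and Griffith [E-G1] proved this for rings containing a field, by means of Hochster's big Cohen–Macaulay modules [H]. Now let $(R,m)$ have mixed characteristic $p$, with $p$ nilpotent or a non-zero-divisor. Theorem 2.11 of [D] gives the inequality in four cases:

a) $p$ is nilpotent;

b) $pM=0$ and $i=1$;

c) $pM=0$ and $p\notin m^2$, provided that balanced or complete almost Cohen–Macaulay algebras exist over complete local domains;

d) every $x\in m-m^2$ is a non-zero-divisor for which the conjecture holds over $R/xR$, and either some such $x$ kills $M$ or $\operatorname{depth}M>0$.

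The proof there combines the embedding theorem, the equicharacteristic theorem, Shimomoto's almost Cohen–Macaulay algebras [Shi] and, in the last two cases, Shamash's description of resolutions over a hypersurface. We treat all four cases at once.

**Theorem 2.6.** *The order ideal conjecture holds over every local ring whose residue field has characteristic $p>0$.*

This statement is known: it follows from the argument of Evans and Griffith together with André's theorem [A1] that big Cohen–Macaulay algebras exist. The difficulty then lies in André's theorem. The shortest proof of that theorem known to us is in Ma's note [Ma], which uses an idea from [A2]; see also [Do]. It avoids almost purity, but it works with perfectoid rings and quotes André's flatness lemma.

Our simplification removes both of these ingredients. Given a complete intersection with equations $f_i$, we write

$$f_i=(p-[t])\,Y_i$$

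in Witt coordinates, with $t$ and the coordinates of $Y_i$ as unknowns. These are equations in characteristic $p$. Modulo $t$, all but the initial ones merely extract $p$-th roots. A count of parameters therefore shows that they form a regular sequence, and this count replaces the flatness lemma (Proposition 2.3). We also choose the complete intersection so that the final non-vanishing can be tested in characteristic $p$.

The other ideas are borrowed. The passage from a domain to a complete intersection and an element $g$ in Theorem 2.4 follows [A2] and [Ma]. Inverting $(g,g^{1/p},\dots)$ in a countable product is Gabber's device [G-R, §17.5]. The ring $W(E)/(p-[t])$ is the familiar untilt of a perfect ring, and Witt vectors were already applied to this problem in [Shi]. Adjoining $f_i/(p-[t])$ is the idea behind prismatic envelopes, which Bhatt and Scholze use to prove the flatness lemma [B-S, Proposition 3.13, Theorem 7.14]; we need none of their theory. Lemma 2.5 and the deduction of Theorem 2.6 go back to Foxby and to Evans and Griffith; see [E-G2, Theorem 1.11] and [S-S, Theorems 1 and 6]. We prove these steps in full.

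Local rings are noetherian, and the unit ideal has infinite grade. A sequence is *weakly regular* on $N$ if each term is a non-zero-divisor on $N$ modulo the preceding terms. It is *regular* if, in addition, the final quotient is non-zero. A module is *balanced big Cohen–Macaulay* if every system of parameters is regular on it. Standard facts on depth and grade can be found in [Br-H].

## Section 1

This section is not used in Section 2. Its argument is a standard one for modules of finite Gorenstein dimension (compare [A-B] and [C-F-H, Lemma 2.17]), and we claim no novelty for it.

**1.1 Theorem** ([D, Theorem 1.2]). *Let $M$ be a finitely generated module of finite projective dimension over a local ring $R$. Let $x_1,\dots,x_t$ be an $R$-sequence which kills $M$, and put $\overline R=R/(x_1,\dots,x_t)$. There is an exact sequence $0\to M\to Q\to T\to 0$ of finitely generated $\overline R$-modules with $\operatorname{pd}_{\overline R}Q<\infty$ and $\operatorname{pd}_RT=t$.*

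*Proof.* The Koszul complex gives $\mathbf R\operatorname{Hom}_R(\overline R,R)\simeq\overline R[-t]$. By adjunction, the duality $(-)^\dagger=\mathbf R\operatorname{Hom}_{\overline R}(-,\overline R)$ agrees over $R$ with $\mathbf R\operatorname{Hom}_R(-,R)[t]$. Since $M$ has a finite free resolution over $R$, the complex $M^\dagger$ has bounded, finitely generated homology, and $M\to M^{\dagger\dagger}$ is an isomorphism.

Resolve $M^\dagger$ by a complex $P_\bullet$ of finite free $\overline R$-modules with $P_j=0$ for $j\ll0$, and put $G_\bullet=\operatorname{Hom}_{\overline R}(P_\bullet,\overline R)$. Then $G_j=0$ for $j\gg0$, and the only homology of $G_\bullet$ is $H_0=M$. Set

$$Q=\operatorname{Coker}(G_1\to G_0),\qquad T=\operatorname{Im}(G_0\to G_{-1}).$$

The sequence $0\to M\to Q\to T\to0$ is exact, and $G_{\ge0}$ is a finite free resolution of $Q$ over $\overline R$.

The depth lemma, applied to the exact sequence $0\to T\to G_{-1}\to G_{-2}\to\cdots$, gives $\operatorname{depth}T\ge\operatorname{depth}\overline R=\operatorname{depth}R-t$. Adding a summand $\overline R$ to both $Q$ and $T$ makes this an equality. Both $M$ and $Q$ have finite projective dimension over $R$, hence so has $T$. The Auslander–Buchsbaum formula gives $\operatorname{pd}_RT=t$. ∎

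## Section 2

**2.1.** We begin by listing the classical facts that will be used.

For a ring $S$ of characteristic $p$, let $W(S)$ be its ring of Witt vectors $w=(w_0,w_1,\dots)$, and write $[a]=(a,0,0,\dots)$. The following can be found in [Se, Chapter II, §§4–6].

- The $j$-th coordinate of a sum or product is a universal polynomial in the coordinates of index at most $j$. The map $w\mapsto w_0$ is a ring homomorphism, and $a\mapsto[a]$ is multiplicative.
- One has $pw=(0,w_0^p,w_1^p,\dots)$.
- If $S$ is perfect, then $W(S)$ is $p$-torsion-free, $p$-adically complete and separated, and $W(S)/pW(S)=S$.

Let $k$ be a perfect field of characteristic $p$, and let $z=z_1,\dots,z_n$ be variables. The $W(k)$-algebra map $W(k)[z]\to W(k[z]/(z)^r)$ given by $z_i\mapsto[z_i]$ kills $(z)^r$. Passing to the limit over $r$, we obtain a homomorphism

$$\theta:W(k)[[z]]\to W(k[[z]]),\qquad \theta(z_i)=[z_i],$$

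whose $0$-th coordinate is reduction modulo $p$.

We write $S_{\rm perf}$ for the direct limit of $S\to S\to\cdots$ under the Frobenius map. It is a perfect ring, and in particular reduced.

Besides Cohen's structure theorem we use four textbook results.

(i) The normalization of a complete local domain is module-finite over it, and is a complete local domain [Sw-H, Theorem 4.3.4].

(ii) A local domain which is not a field is dominated by a discrete valuation ring of its fraction field [Sw-H, Theorem 6.3.3].

(iii) If one system of parameters of a local ring $(A,m)$ is regular on a module $N$, then the $m$-adic completion of $N$ is balanced big Cohen–Macaulay [Br-H, Corollary 8.5.3].

(iv) Every local ring has a flat local extension which is complete and has perfect residue field ([EGA, $0_{\rm III}$, 10.3.1], followed by completion).

**2.2 Lemma.** *Let $E$ be a perfect ring of characteristic $p$, let $t\in E$ be a non-zero-divisor, and put $B=W(E)/(p-[t])$. Then $B/pB=E/tE$, the element $p$ is a non-zero-divisor on $B$, and $B$ is reduced.*

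*Proof.* Write $\xi=p-[t]$. The first assertion is clear. If $pw=\xi y$ in $W(E)$, then $ty_0=0$. Hence $y=py'$ and $w=\xi y'$, which proves the second.

For the third it suffices to show that $u^p=0$ implies $u=0$. Let $\pi\in B$ be the image of $[t^{1/p}]$. Then $\pi^p=p$ and $B/\pi B=E/t^{1/p}E$. If $w\in W(E)$ lifts $u$, then $w_0^p\in tE$, so $w_0\in t^{1/p}E$. Thus $u=\pi u'$ for some $u'\in B$. Since $p(u')^p=0$, we also have $(u')^p=0$.

Repeating this step, we find $u=u^{(0)},u^{(1)},\dots$ in $B$ with $u^{(r)}=pu^{(r+1)}$. Choose lifts $w^{(r)}\in W(E)$ and write $w^{(r)}=pw^{(r+1)}+\xi y^{(r)}$. As $W(E)$ is $p$-adically complete and separated, $w^{(0)}=\xi\sum_r p^ry^{(r)}$. Hence $u=0$. ∎

The next proposition is the central step.

**2.3 Proposition.** *Let $k$ be a perfect field of characteristic $p$, and let*

$$C=W(k)[[z_1,\dots,z_n]]/(f_1,\dots,f_c),\qquad d=n+1-c\ge1.$$

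*Suppose that $p,x_2,\dots,x_d$ generate an $m_C$-primary ideal of $C$, and let $g\in m_C$. Then there is a reduced $C$-algebra $B$ such that*

1. *there is a $C$-algebra map $B\to V:=(C/pC)_{\rm perf}$;*
2. *the sequence $p,x_2,\dots,x_d$ is regular on $B$;*
3. *$g$ has a $p^e$-th root in $B$ for every $e\ge0$.*

*Proof.* We may add one variable and one equation setting it equal to a lift of $g$. This changes neither $C$ nor $d$. So assume that $g$ is the image of $z_n$. Put $\overline D=k[[z_1,\dots,z_n]]$, and lift the classes of $x_2,\dots,x_d$ in $C/pC$ to elements of $\overline D$ with the same names.

*The equations.* Consider the polynomial rings

$$\Lambda_N=\overline D[\,t,\ Y_{ij}: 1\le i\le c,\ 0\le j\le N\,],\qquad\Lambda=\bigcup_N\Lambda_N .$$

Put $Y_i=(Y_{i0},Y_{i1},\dots)\in W(\Lambda)$. Write $\theta(f_i)=(f_{i0},f_{i1},\dots)$, so that $f_{i0}$ is $f_i$ modulo $p$. With the convention $Y_{i,-1}=0$, define

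$$\Phi_{ij}=\big(\theta(f_i)+[t]Y_i\big)_j-Y_{i,j-1}^{\,p}\ \in\Lambda_j .$$

By the formula for multiplication by $p$, the vanishing of all the $\Phi_{ij}$ in a $\Lambda$-algebra means that, in its Witt ring,

$$\theta(f_i)=(p-[t])\,Y_i\qquad(1\le i\le c).\tag{1}$$

Setting $t=0$ in the definition gives

$$\Phi_{ij}\equiv f_{ij}-Y_{i,j-1}^{\,p}\pmod t.\tag{2}$$

Extend the natural map $\overline D\to V$ to $\psi:\Lambda\to V$ by $t\mapsto0$ and $Y_{ij}\mapsto f_{i,j+1}^{1/p}$. The $f_{i0}$ vanish in $V$, so by (2) the map $\psi$ kills every $\Phi_{ij}$. The ring $V$ has a unique maximal ideal, with residue field $k$. Let $\mathfrak n\subset\Lambda$ be its preimage, and put

$$S=\Lambda_{\mathfrak n}/(\Phi_{ij}:\text{all }i,j),\qquad E=S_{\rm perf}.$$

Then $\psi$ induces a map $E/tE\to V$.

*The count of parameters.* The local ring $L_N=(\Lambda_N)_{\mathfrak n\cap\Lambda_N}$ is regular of dimension $n+1+c(N+1)$. Consider the following $c(N+1)+d$ elements of its maximal ideal:

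$$\Phi_{ij}\ \ (1\le i\le c,\ 0\le j\le N),\qquad t,\ x_2,\dots,x_d.\tag{3}$$

By (2), the quotient of $L_N$ by these elements is a localization of

$$\big(C/(p,x_2,\dots,x_d)\big)[\,Y_{ij}:j\le N\,]\Big/\big(Y_{ij}^{\,p}-f_{i,j+1}:j<N\big).$$

This ring is module-finite over the polynomial ring in $Y_{1N},\dots,Y_{cN}$ with coefficients in the artinian ring $C/(p,x_2,\dots,x_d)$. The quotient therefore has dimension at most

$$c=\dim L_N-\big(c(N+1)+d\big).$$

Hence (3) is part of a system of parameters of $L_N$. It remains so when $t,x_2,\dots,x_d$ are raised to the $q$-th power, for any $q=p^e$.

Since $L_N$ is Cohen–Macaulay, the sequence $t^q,x_2^q,\dots,x_d^q$ is regular on $L_N/(\Phi_{ij}:j\le N)$. Direct limits preserve weak regularity, so it is weakly regular on $S$. In the direct system defining $E$, the sequence $t,x_2,\dots,x_d$ of the initial copy of $S$ becomes $t^q,x_2^q,\dots,x_d^q$ in the $e$-th copy. Thus $t,x_2,\dots,x_d$ is weakly regular on $E$.

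*The algebra.* Put $B=W(E)/(p-[t])$. By (1), the composite

$$W(k)[[z]]\xrightarrow{\ \theta\ }W(\overline D)\to W(E)\to B$$

kills every $f_i$. Hence $B$ is a $C$-algebra. By Lemma 2.2 it is reduced, $p$ is a non-zero-divisor on it, and $B/pB=E/tE$. This identification respects the action of $\overline D$, because the $0$-th coordinate of $\theta$ is reduction modulo $p$.

The map $B\to E/tE\to V$ proves assertion 1. The sequence $p,x_2,\dots,x_d$ is weakly regular on $B$ and generates a proper ideal of $V$, which proves assertion 2. Finally $g$ maps to $[z_n]$, which has the roots $[z_n^{1/p^e}]$. ∎

We now pass from complete intersections to domains.

**2.4 Theorem** (Hochster [H], André [A1]). *A complete local domain $A$ with perfect residue field of characteristic $p>0$ has a balanced big Cohen–Macaulay module.*

*Proof.* Put $d=\dim A$. If $d\le1$, then $A$ itself will do, so let $d\ge2$. By 2.1(i) we may replace $A$ by its normalization, since systems of parameters remain systems of parameters and the residue field remains perfect. Call this field $k$.

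Write $A=D/I$, and choose a sequence $\mathbf x$ in $D$ and a prime $\mathfrak q\supseteq I$ as follows.

- If $A$ has characteristic $0$, take $D=W(k)[[z_1,\dots,z_n]]$, with the presentation chosen so that $\mathbf x=p,z_1,\dots,z_{d-1}$ maps to a system of parameters of $A$. Take $\mathfrak q$ minimal over $I+pD$.
- If $A$ has characteristic $p$, take $D=k[[z_1,\dots,z_n]]$, with $\mathbf x=z_1,\dots,z_d$ mapping to a system of parameters of $A$. Take $\mathfrak q=I$.

In both cases $p\in\mathfrak q\ne m_D$, and $A_{\mathfrak q}$ is a discrete valuation ring or a field. As $D_{\mathfrak q}$ and $A_{\mathfrak q}$ are regular, $ID_{\mathfrak q}$ is minimally generated by $c=\operatorname{height}I=\dim D-d$ elements. Note also that $\dim D/(\mathbf x)=c$.

Choose $f_1,\dots,f_c\in I$ successively, with $f_j$ outside the minimal primes of $(\mathbf x,f_1,\dots,f_{j-1})$ and outside the ideal

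$$D\cap\big((f_1,\dots,f_{j-1})+\mathfrak qI\big)D_{\mathfrak q}.$$

Those primes have height less than $\dim D$. They do not contain $I$, because $I+(\mathbf x)$ is $m_D$-primary. The displayed ideal does not contain $I$, because $j-1<c$. Prime avoidance allows one ideal which is not prime, so the choice is possible.

Then $\mathbf x$ generates an $m_C$-primary ideal of $C=D/(f_1,\dots,f_c)$. By Nakayama's lemma the $f_j$ generate $ID_{\mathfrak q}$. Since $\mathfrak q\neq m_D$, we can choose

$$g\in m_D-\mathfrak q\quad\text{with}\quad gI\subseteq(f_1,\dots,f_c).$$

There is a reduced $C$-algebra $B$ on which $\mathbf x$ is regular, which contains elements $g_e$ with $g_e^{p^e}=g$ for all $e\ge0$, and which maps as a $C$-algebra to $(C/pC)_{\rm perf}$. In characteristic $0$ this is Proposition 2.3. In characteristic $p$ take $B=C_{\rm perf}$; here $C$ is a complete intersection of dimension $d$, so all Frobenius powers of $\mathbf x$ are regular on $C$.

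Put

$$\gamma=(g_0,g_1,g_2,\dots)\in B^{\mathbb N},\qquad B'=B^{\mathbb N}[1/\gamma].$$

For $a\in I$ we have $(g_ea)^{p^e}=ga^{p^e}=0$ in $B$, so $g_ea=0$. Thus $\gamma I=0$, and $B'$ is an $A$-algebra. Products and localizations preserve weak regularity, so $\mathbf x$ is weakly regular on $B'$.

Suppose that $(\mathbf x)B'=B'$. Then $\gamma^s\in(\mathbf x)B^{\mathbb N}$ for some $s$, and hence $g_e^s\in(\mathbf x)B$ for every $e$. By 2.1(ii) there is an integer-valued valuation $v$ which is non-negative on $D/\mathfrak q$ and positive on its maximal ideal. Extend it to $(D/\mathfrak q)_{\rm perf}$ by $v(a^{1/p^e})=v(a)/p^e$. Applying the map

$$B\to(C/pC)_{\rm perf}\to(D/\mathfrak q)_{\rm perf}$$

and then $v$, we get $s\,v(g)/p^e\ge1$ for every $e$. This is impossible, since $g\notin\mathfrak q$ makes $v(g)$ finite.

Hence $\mathbf x$ is regular on $B'$, and 2.1(iii) completes the proof. ∎

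**2.5 Lemma.** *Let $(R,m)$ be a local ring, let $\mathbf y=y_1,\dots,y_s$ be an $R$-sequence, and let $P$ be an associated prime of $R/(\mathbf y)$. Let $N$ be a balanced big Cohen–Macaulay module over $R/P$. If $M$ is a finitely generated $R$-module of finite projective dimension, then $\operatorname{Tor}^R_n(M,N)=0$ for $n>s$.*

*Proof.* Let $\mathfrak q\supseteq P$ be prime. The depth of a finitely generated module over a local ring is at most the dimension of each of its associated primes [Br-H, Proposition 1.2.13]. With the Auslander–Buchsbaum formula this gives

$$\operatorname{pd}M_{\mathfrak q}\le\operatorname{depth}R_{\mathfrak q}=s+\operatorname{depth}(R/(\mathbf y))_{\mathfrak q}\le s+\operatorname{height}(\mathfrak q/P).\tag{4}$$

Put $d=\dim R/P$. For $1\le j\le d$ let

$$Z_j=\{\mathfrak q\in\operatorname{Spec}R\mid\operatorname{pd}M_{\mathfrak q}\ge s+j\}.$$

This set is closed, being the non-free locus of the $(s+j-1)$-th syzygy of $M$.

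Choose $x_1,\dots,x_d\in m$ successively, so that $x_j$ lies in every prime of $Z_j$ and in no minimal prime of $P+(x_1,\dots,x_{j-1})$. Each of these minimal primes has height at most $j-1$ over $P$. It therefore differs from $m$ and, by (4), lies outside $Z_j$. So prime avoidance permits the choice. The $x_j$ form a system of parameters of $R/P$, and hence an $N$-sequence.

Put $N_j=N/(x_1,\dots,x_j)N$. We show by descending induction on $j$ that $\operatorname{Tor}^R_n(M,N_j)=0$ for $n>s+j$. For $j=d$ this follows from (4) with $\mathfrak q=m$.

Assume the statement for some $j\ge1$, and let $n\ge s+j$. The exact sequence

$$0\to N_{j-1}\xrightarrow{x_j}N_{j-1}\to N_j\to0$$

shows that $x_j$ is a non-zero-divisor on $\operatorname{Tor}^R_n(M,N_{j-1})$. This module vanishes when $x_j$ is inverted, because $\operatorname{pd}M_{\mathfrak q}<s+j$ whenever $x_j\notin\mathfrak q$. Hence it is zero. The case $j=0$ is the lemma. ∎

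We can now prove the main theorem.

**2.6 Theorem.** *Let $(R,m)$ be a local ring whose residue field has characteristic $p>0$, and let $M$ be a finitely generated $R$-module of finite projective dimension. For every $i>0$ and every minimal generator $\beta$ of the $i$-th minimal syzygy $S_i$ of $M$, we have $\operatorname{grade}\mathcal O_{S_i}(\beta)\ge i$.*

*Proof.* Let $(F_\bullet,\partial)$ be the minimal free resolution of $M$. Write $\beta=\partial(e)$, where $e\in F_i$ is part of a basis. Let $J\subseteq m$ be the ideal generated by the coordinates of $\beta$ in $F_{i-1}$. Since $J\subseteq\mathcal O_{S_i}(\beta)$, it suffices to prove that $\operatorname{grade}J\ge i$.

A flat local extension preserves minimal resolutions, bases and grades. By 2.1(iv) we may therefore assume that $R$ is complete with perfect residue field.

Let $\mathbf y=y_1,\dots,y_s$ be a maximal $R$-sequence in $J$. Then $J$ lies in an associated prime $P$ of $R/(\mathbf y)$. By Theorem 2.4 there is a balanced big Cohen–Macaulay module $N$ over $R/P$. In particular $N\ne mN$.

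Suppose that $s<i$. Then $H_i(F_\bullet\otimes N)=0$ by Lemma 2.5. For every $u\in N$ the element $e\otimes u$ is a cycle, since $JN=0$. It is therefore a boundary, and lies in $m(F_i\otimes N)$ by minimality of $F_\bullet$. Reading off the coefficient of $e$, we get $u\in mN$. Thus $N=mN$, a contradiction. ∎

**2.7 Corollary** ([D, Theorem 2.11]). *In each of the cases* a)–d) *of the introduction, $\operatorname{grade}\mathcal O_{S_i}(\beta)\ge i$. No assumption on almost Cohen–Macaulay algebras is needed in* c), *and none on the rings $R/xR$ is needed in* d).

*Proof.* In every case the residue field has characteristic $p$, so Theorem 2.6 applies. ∎

**2.8 Corollary.** *In a local ring $R$ of residue characteristic $p>0$, every minimal generator of an ideal $I$ of finite projective dimension is a non-zero-divisor.*

*Proof.* We may assume that $I$ is proper. Apply Theorem 2.6 with $M=R/I$ and $i=1$. If $\beta$ is a minimal generator of $I$ and $a\beta=0$, then $a$ kills $\mathcal O_I(\beta)$. This ideal contains a non-zero-divisor, so $a=0$. ∎

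**Remark.** Corollary 2.8 contains [D, Corollary 2.12], and Theorem 2.6 contains [D, Corollary 2.13] in positive residue characteristic. In residue characteristic $0$ the ring contains a field, and these statements follow from [E-G1].
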